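\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{que}[prop]{Question}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
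\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\In}{\mathbf{in}}
\newcommand{\hvol}{\widehat{\rm vol}}

\numberwithin{equation}{section}

\title[Plt blowups and volume densities]{On plt blowups and volume densities of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A klt singularity is known to admit a $\delta$-plt blowup for some $\delta>0$ controlled by its dimension, local volume and boundary coefficients. We show that one can take $\delta=\eta\theta/25$, where $\theta$ is the volume density and $\eta$ is a lower bound for the coefficients. This bound does not involve the dimension, and it is optimal up to the numerical constant. We also find the sharp form of Zhuang's inequality between log canonical thresholds and local volumes.
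\end{abstract}

\maketitle

\section{Introduction}

Every klt singularity admits a plt blowup, and this blowup degenerates the singularity to an orbifold cone over a log Fano pair. To use the degeneration in boundedness problems, one needs the blowup to be $\delta$-plt for a definite $\delta>0$, see \cite{HLM}. Han, Liu and Qi predicted that such a $\delta$ is governed by the local volume $\hvol(x,X,\Delta)$ of \cite{Li18}.

\begin{conj}[{\cite[Conjecture 1.6]{HLQ23}}]\label{conj:HLQ}
Given $n\in\bN^*$ and $\varepsilon,\eta>0$, there is some $\delta=\delta(n,\varepsilon,\eta)>0$ with the following property. If $x\in(X,\Delta)$ is a klt singularity of dimension $n$, the nonzero coefficients of $\Delta$ are at least $\eta$, and $\hvol(x,X,\Delta)\ge\varepsilon$, then $x\in (X,\Delta)$ admits a $\delta$-plt blowup.
\end{conj}

It follows from this statement that such singularities are log bounded up to special degeneration. The surface case was settled in \cite{HLQ23}. Zhuang \cite{Zhu-I} proved the conjecture in dimension three (see also \cite{LMS}), and reduced the general case to an upper bound on the minimal log discrepancy of Koll\'ar components. Xu and Zhuang \cite[Theorem 1.3]{XZ24} obtained that bound from their boundedness theorem for K-semistable log Fano cones, so the conjecture now holds in every dimension; see \cite{HLQ24} for real coefficients. The number $\delta$ in these works comes from boundedness theorems. It is not explicit, and its dependence on $n$, $\varepsilon$ and $\eta$ is left undetermined.

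Our main result determines this dependence. The \emph{volume density} of an $n$-dimensional klt singularity is $\hvol(x,X,\Delta)/n^n$. It lies in $(0,1]$.

\begin{thm}[=Theorem \ref{thm:plt}]\label{main:plt}
Let $x\in(X,\Delta)$ be a klt singularity of dimension $n\ge2$ and volume density $\theta$. Assume that the nonzero coefficients of $\Delta$ are at least $\eta$, where $0<\eta\le1$. Then $x\in(X,\Delta)$ admits a $\delta$-plt blowup with
\[
\delta=\min\left\{\frac{4\eta}{5},\frac1{25}\right\}\cdot\theta\ \ge\ \frac{\eta\theta}{25}.
\]
The blowup can be chosen so that the induced special degeneration preserves the local volume.
\end{thm}

Thus Conjecture \ref{conj:HLQ} holds with $\delta=\eta\varepsilon/(25n^n)$, and when it is phrased in terms of the density it holds uniformly in the dimension. For example, a klt singularity without boundary has a $\frac{\theta}{25}$-plt blowup.

Only the numerical constant can be improved. There are surface singularities, with $\eta$ and $\theta$ arbitrarily small, that have no $4\eta\theta$-plt blowup. Moreover, in each fixed dimension the order $\eta\varepsilon$ is the best possible (Example \ref{ex:Brieskorn}).

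One of the auxiliary estimates also sharpens \cite[Theorem 1.3]{Zhu-I}, according to which $\lct_x(X,\Delta;\Delta)\ge c(n)\cdot\hvol(x,X,\Delta)$ for some $c(n)>0$.

\begin{thm}[=Theorem \ref{thm:lct}]\label{main:lct}
Let $x\in(X,\Delta)$ be a klt singularity of volume density $\theta$, with $X$ $\bQ$-Gorenstein and $x\in\Supp(\Delta)$. Then
\[
\lct_x(X,\Delta;\Delta)\ge\frac{\theta}{1-\theta}.
\]
\end{thm}

Equality occurs for every $n$ and every $\theta\in(0,1)$, see Example \ref{ex:hyperplane}. In particular, the best value of $c(n)$ is $n^{-n}$. This complements Han's sharp comparison of local volumes with minimal log discrepancies \cite{Han26}.

\subsection{Outline of proofs}

We do not bound the log discrepancy of the Koll\'ar component, or Cartier indices on its blowup. Instead we show that a divisor of small log discrepancy over the blowup creates a symmetry, and we choose the blowup so that this symmetry cannot exist.

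We start from the stable degeneration \cite{XZ25} of the singularity to a K-semistable log Fano cone $W$. Section \ref{sect:estimates} contains a volume estimate for valuations on $W$, and transfers it to cones that degenerate to $W$. The estimate combines the convex geometry of \cite{LX18} with a barycenter argument of the kind used in \cite{Fuj19,BJ20}. The transfer passes to initial ideals, following \cite{dFEM04,LX20}.

The main new ingredient is Theorem \ref{thm:action}. Suppose that a finite cyclic subgroup of the scaling action on such a cone acts with small non-negative weights. Then these weights extend to an action of $\bG_m$. To prove this, we interpolate a finite orbit by a monomial curve. If the curve left the cone, two suitably chosen orbits would give a valuation that violates the volume estimate.

In Section \ref{sect:blowup} we vary the weights that define the degeneration to $W$, as in \cite[Lemma 2.10]{LX18}, but we push them to an extreme point of a union of Gr\"obner cones (cf.\ \cite{MR88}). If the resulting plt blowup were not $\delta$-plt, then Theorem \ref{thm:action} would give a new direction in which the weights can be moved both forwards and backwards. This is impossible at an extreme point.

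\section{Preliminaries}

\subsection{Notation and conventions}

We work over $\bC$ and use the terminology of \cite{KM98}. Boundaries may have real coefficients. A singularity $x\in(X,\Delta)$ is a closed point on an affine pair of dimension $n\ge2$, and we shrink $X$ around $x$ when convenient. We write $A_{X,\Delta}$ for the log discrepancy and $\fa_d(v)=\{f\mid v(f)\ge d\}$ for valuation ideals. A plt pair is \emph{$\delta$-plt} if all exceptional divisors over it have log discrepancy greater than $\delta$.

If $B\ge0$ and $K_X+B$ is $\bR$-Cartier, the multiplier ideal $\cJ(X,B;\fb^c)$ consists of the functions $f$ such that $A_{X,B}(u)+u(f)>c\cdot u(\fb)$ for all divisorial valuations $u$ with center on $X$. It is enough to test the divisors on one log resolution. So when the data are torus invariant, it is enough to test invariant valuations.

\subsection{Local volumes}

The local volume of a klt singularity is
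\[
\hvol(x,X,\Delta)=\inf_v A_{X,\Delta}(v)^n\cdot\vol(v),
\]
where $v$ runs through the valuations centered at $x$ with finite log discrepancy. The infimum is attained \cite{Blu18} and is at most $n^n$ \cite{LiuX19}. It is lower semicontinuous in $\bR$-Gorenstein families of klt singularities, and in particular as a function of $x$ \cite{BL21}. For real coefficients, see \cite[Section 2]{Zhu-II}.

If $\fc_\bullet$ is a graded sequence of $\fm_x$-primary ideals, then by \cite[Theorem 3.8]{LM09} the Hilbert--Samuel multiplicities satisfy
\begin{equation}\label{eq:mult}
\lim_{l\to\infty}\frac{\mult(\fc_l)}{l^n}=\lim_{l\to\infty}\frac{\dim(\cO_X/\fc_l)}{l^n/n!}.
\end{equation}

\subsection{Degenerations}\label{sect:degeneration}

Let $X=\Spec R$ be normal. Let $v$ be a valuation with cyclic value group, not necessarily centered on $X$, and rescale it for the moment to take values in $\bZ$. Assume that
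\[
\cR=\bigoplus_{j\in\bZ}\fa_j(v)s^{-j}\subseteq R[s,s^{-1}]
\]
is finitely generated and that $\gr_vR$ is normal. Then $\cX=\Spec\cR\to\bA^1_s$ degenerates $X$ to $X_0=\Spec\gr_vR$. It is smooth along the smooth locus of $X_0$. Hence every divisor $B$ on $X$ has a degeneration $\ini_v(B)=\cB|_{X_0}$, where $\cB$ is the closure of $B\times\bG_m$. This operation is linear and takes effective Weil divisors to effective Weil divisors. In particular, it preserves lower bounds on nonzero coefficients.

The function $s^{-v(f)}f$ restricts to the initial form $\ini_v f$ on $X_0$. Therefore
\begin{equation}\label{eq:div}
\begin{aligned}
\ini_v(\dv f)&=\dv(\ini_vf),\\
\ini_v\big(\dv(df_1\wedge\dots\wedge df_n)\big)&=\dv(d\ini_vf_1\wedge\dots\wedge d\ini_vf_n),
\end{aligned}
\end{equation}
where in the second formula the $\ini_vf_i$ are assumed to be algebraically independent. If $K_X+B\sim_\bR0$, then $K_\cX+\cB\sim_\bR0$, because $X_0$ is an irreducible principal divisor.

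\begin{lem}\label{lem:restriction}
Assume that $B\ge0$ and $K_X+B\sim_\bR0$. Then for every nonzero ideal $\fb\subseteq R$ and every $c>0$,
\[
\cJ\big(X_0,\ini_v(B);\ini_v(\fb)^c\big)\subseteq\ini_v\big(\cJ(X,B;\fb^c)\big).
\]
\end{lem}

\begin{proof}
For an ideal $\fj\subseteq R$, the ideal $\tilde\fj=\cR\cap\fj[s,s^{-1}]$ restricts to $\ini_v(\fj)$ on $X_0$. If $\fj=\cJ(X,B;\fb^c)$, then $\cJ(\cX,\cB;\tilde\fb^c)\subseteq\tilde\fj$, since the family is trivial over $\bG_m$. Now apply the restriction theorem \cite[Theorem 9.5.13]{Laz04}, whose proof by local vanishing is the same for real coefficients.
\end{proof}

\subsection{Koll\'ar components}\label{sect:kc}

A \emph{plt blowup} of a klt singularity $x\in(X,\Delta)$ is a projective birational morphism $\pi\colon Y\to X$ whose exceptional locus is a prime divisor $E=\pi^{-1}(x)$, such that $-E$ is $\pi$-ample and $(Y,\Delta_Y+E)$ is plt. Here $\Delta_Y=\pi^{-1}_*\Delta$. The divisor $E$ is called a \emph{Koll\'ar component}. We speak of a \emph{$\delta$-plt blowup} if the pair is $\delta$-plt near $E$. We write $(K_Y+\Delta_Y+E)|_E=K_E+\Delta_E$.

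A divisor $E$ over $x$ is a Koll\'ar component if and only if $R'=\gr_{\ord_E}R$ is finitely generated and the degeneration $(X'=\Spec R',\Delta')$ is klt, see \cite[Section 2.4]{LX20} and \cite[Theorem 4.1]{XZ25}. In this case $E=\Proj R'$, and away from its vertex $(X',\Delta')$ is a Seifert $\bG_m$-bundle with orbifold base $(E,\Delta_E)$. For $0\ne f\in R$, set
\[
D_f=\pi^*\dv(f)-\ord_E(f)E.
\]
This is an effective $\bQ$-Cartier divisor, and $D_f|_E$ pulls back to the divisor of the initial form $f'\in R'$ of $f$. By inversion of adjunction,
\begin{equation}\label{eq:adjunction}
(X',\Delta'+c\dv f')\text{ is lc}\ \Longrightarrow\ (Y,\Delta_Y+E+cD_f)\text{ is lc near }E.
\end{equation}

\subsection{Stable degenerations}

A \emph{log Fano cone} is an affine klt pair $(W=\Spec S,\Delta_W)$ with an effective action of a torus $T$, such that one closed point, the vertex, lies in all orbit closures. An \emph{eigenfunction} is a nonzero $T$-homogeneous element of $S$. Let $\ft=\mathrm{Hom}(\bG_m,T)\otimes\bR$. For $\xi\in\ft$ and an eigenfunction $f$, we denote by $\xi(f)$ the weight of $f$ with respect to $\xi$. We write $\xi'\le\xi$ if $\xi'(f)\le\xi(f)$ for all eigenfunctions $f$.

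We call $\xi$ a \emph{Reeb vector} if it is positive on all non-constant eigenfunctions. It then defines a valuation centered at the vertex, also denoted by $\xi$. Every effective invariant $\bR$-Cartier divisor has the form $H=\sum c_j\dv(f_j)$ with $c_j>0$ and eigenfunctions $f_j$, and we set $\xi(H)=\sum c_j\xi(f_j)$.

The triple $(W,\Delta_W;\xi)$ is \emph{K-semistable} if $\xi$ computes the local volume of the vertex. We then always normalize $\xi$ by $A_{W,\Delta_W}(\xi)=n$, so that $\vol(\xi)$ is the volume density.

\begin{thm}\label{thm:SDC}
Let $x\in(X,\Delta)$ be a klt singularity. There is a K-semistable log Fano cone $(W,\Delta_W;\xi)$ of the same volume density with the following property. For every $\Lambda>1$, some positive multiple $v_0$ of the valuation of a Koll\'ar component degenerates $(X,\Delta)$ to $(W,\Delta_W)$, and the grading of $S=\gr_{v_0}R$ is given by a Reeb vector $\xi_0$ with $\xi_0\le\xi\le\Lambda\xi_0$.
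\end{thm}

\begin{proof}
The cone is the degeneration induced by the minimizer \cite[Theorem 1.2]{XZ25}. Nearby rational perturbations of the minimizer are Koll\'ar components with the same degeneration \cite[Lemma 2.10 and Proposition 2.59]{LX18}. For real coefficients see \cite[Theorem 2.19]{Zhu-II} and \cite[Section 3.1]{Han26}.
\end{proof}

\section{Estimates on log Fano cones}\label{sect:estimates}

In this section we prove Theorem \ref{main:lct} and prepare the estimates needed later. Here and in Section \ref{sect:action}, $(W=\Spec S,\Delta_W;\xi)$ is a K-semistable log Fano cone with torus $T$, dimension $n$ and volume density $\theta$. We abbreviate $A_{W,\Delta_W}$ to $A$.

\subsection{A volume inequality}

\begin{lem}\label{lem:volume}
Let $u$ be a $T$-invariant divisorial valuation with center on $W$, and let $H$ be an effective $T$-invariant $\bR$-Cartier divisor.
\begin{enumerate}
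\item We have $u(H)\le A(u)\cdot\xi(H)$. Hence $(W,\Delta_W+cH)$ is lc if $c\cdot\xi(H)\le1$.
\item If $u$ is centered at the vertex, then
\[
\big(A(u)+u(H)\big)^n\cdot\vol(u)\ge n^n\theta\cdot\big(1+\xi(H)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We use the convex body construction of \cite{LX18}. Write each eigenfunction as $\phi\chi^\alpha$, where $\alpha$ is its weight and $\phi\in\bC(W)^T$. The restriction of $u$ to $\bC(W)^T$ is divisorial or trivial, so it is refined by a flag valuation $\nu$ of this field. The points $(\alpha,\nu(\phi))\in\bZ^n$ span a closed convex cone, on which $\xi$ and $u$ are non-negative linear functions. Let $P$ be the slice $\{\xi=1\}$ of this cone. It is a convex body of dimension $n-1$, which we equip with the Lebesgue probability measure. Counting lattice points gives
\[
\vol(a\xi+bu)=\theta\int_P(a+bu)^{-n}
\]
whenever $a,b\ge0$ and the invariant valuation $a\xi+bu$ is centered at the vertex. Moreover $A(a\xi+bu)=an+bA(u)$. The normalized volume of $\xi+bu$ has non-negative derivative at $b=0$, so
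\[
A(u)\ge n\int_Pu.
\]
A non-negative affine function on $P$ is at most $n$ times its average. Since
\[
\xi(H)\cdot\min\nolimits_Pu\le u(H)\le\xi(H)\cdot\max\nolimits_Pu,
\]
we get (1).

For (2), put $\lambda=\min_Pu>0$ and define $\mu\ge\lambda$ by $\lambda+(n-1)\mu=n\int_Pu$. For $s\in[0,1]$, let $Q(s)$ be the least $y\ge\lambda$ such that $P\cap\{u\le y\}$ has measure at least $s^{n-1}$. Then $Q(0)=\lambda$, and $Q$ is convex by the Brunn--Minkowski inequality. With respect to the measure $d(s^{n-1})$, the function $Q$ has the same distribution as $u$, and the same mean as $Q_0(s)=\lambda+(\mu-\lambda)s$. So there is some $s_0$ such that $Q\le Q_0$ on $[0,s_0]$ and $Q\ge Q_0$ on $[s_0,1]$. As $\psi(y)=y^{-n}$ is convex,
\[
\int_0^1\big(\psi(Q)-\psi(Q_0)\big)\,d(s^{n-1})\ge\int_0^1\big(\psi'(Q_0)-\psi'(Q_0(s_0))\big)(Q-Q_0)\,d(s^{n-1})\ge0.
\]
An antiderivative of $(n-1)s^{n-2}Q_0^{-n}$ is $\lambda^{-1}(s/Q_0)^{n-1}$. Thus $\vol(u)\ge\theta/(\lambda\mu^{n-1})$. On the other hand, the AM--GM inequality gives
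\[
\big(A(u)+u(H)\big)^n\ge\big((1+\xi(H))\lambda+(n-1)\mu\big)^n\ge n^n(1+\xi(H))\lambda\mu^{n-1}.
\]
The product of these two inequalities is (2).
\end{proof}

\subsection{Admissible cones}\label{sect:admissible}

\begin{defn}
Let $R'=\bigoplus_{d\ge0}R'_d$ be a finitely generated normal graded domain with $R'_0=\bC$, whose degrees generate a cyclic group $\epsilon\bZ\subseteq\bR$. Let $\Delta'\ge0$ be a homogeneous divisor on $X'=\Spec R'$ such that $K_{X'}+\Delta'$ is $\bR$-Cartier. We call $(X',\Delta')$ an \emph{admissible cone} if it comes with a homogeneous valuation $v'$ with cyclic value group that degenerates it to $(W,\Delta_W)$, in such a way that the grading by $d$ on $S=\gr_{v'}R'$ is given by a Reeb vector $\xi'\le\xi$.
\end{defn}

We allow $v'$ to be trivial, so $W$ itself is admissible for a suitable grading.

Given an admissible cone, we degenerate functions, ideals and divisors on $X'$ to $T$-invariant ones on $W$. We also do this on $X'\times\bA^1_t$, after choosing a positive degree $\deg t\in\epsilon\bQ$. The procedure is to take, in this order,
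\begin{enumerate}
\item[(a)] the part of highest total degree,
\item[(b)] the term with the highest power of $t$ (if $t$ is present),
\item[(c)] the initial form for $v'$, where $v'(t)=0$,
\item[(d)] the initial forms for the elements of a fixed basis of $\mathrm{Hom}(\bG_m,T)$.
\end{enumerate}
We denote the result by $\In(\cdot)$. Each step is a degeneration as in Section \ref{sect:degeneration}, so Lemma \ref{lem:restriction} holds for $\In$. The operation $\In$ takes graded sequences of ideals to graded sequences, and it preserves the codimension of one ideal in another. Steps (c) and (d) also preserve the dimension of the part of an ideal lying in each $R'_dt^i$.

\begin{lem}\label{lem:admissible}
An admissible cone $(X',\Delta')$ is klt and has volume density at least $\theta$ at every point. If $\xi\le\Lambda\xi'$, then $(X',\Delta'+\frac1{\Lambda d}\dv f)$ is lc for all $d>0$ and $0\neq f\in R'_d$.
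\end{lem}

\begin{proof}
Steps (c) and (d) are $\bR$-Gorenstein families of cones, and $\xi(\In f)\le\Lambda d$. So near the vertex the assertions follow from inversion of adjunction, lower semicontinuity of local volumes and Lemma \ref{lem:volume}(1). The $\bG_m$-action extends them to all of $X'$.
\end{proof}

\begin{lem}\label{lem:standard}
Let $(X',\Delta')$ be an admissible cone, and let $B\ge0$ be a homogeneous divisor such that $K_{X'}+B$ is $\bR$-Cartier. Let $\fb_\bullet$ be a graded sequence of ideals of finite colength with
\[
\limsup_{l\to\infty}\frac{\dim(R'/\fb_l)}{l^n/n!}\le\kappa n^n,
\]
and let $\fj$ be an ideal containing $\cJ(X',B;\fb_l^{1/l})$ for all $l$. Suppose that $h\notin\In(\fj)$ is an eigenfunction such that $H=\Delta_W+\dv(h)-\In(B)$ is effective. Then $1+\xi(H)\le\kappa/\theta$.
\end{lem}

\begin{proof}
Let $\fc_l=\In(\fb_l)$. By Lemma \ref{lem:restriction}, $h\notin\cJ(W,\In(B);\fc_l^{1/l})$. So some $T$-invariant divisorial valuation $u$ satisfies
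\[
A(u)+u(H)=A_{W,\In(B)}(u)+u(h)\le u(\fc_l)/l.
\]
The left side is positive, hence $u$ is centered at the vertex. As $u(\fc_l)^n\vol(u)\le\mult(\fc_l)$, Lemma \ref{lem:volume}(2) gives $n^n\theta(1+\xi(H))\le\mult(\fc_l)/l^n$. Let $l\to\infty$ and use \eqref{eq:mult}.
\end{proof}

\begin{cor}\label{cor:degree}
Let $(X',\Delta')$ be an admissible cone.
\begin{enumerate}
\item The homogeneous functions of degree at most $2/\theta$ define a morphism on $X'$ that is finite and birational onto its image. The same holds on $W$ for the eigenfunctions $h$ with $\xi(h)\le2/\theta$.
\item There is a homogeneous $\bR$-Cartier divisor $H'\ge\Delta'$ with
\[
\deg H'\le\xi(\In H')\le\frac1\theta-1.
\]
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $p_1\ne p_2$ be closed points of $X'$. Choose valuations $w_i$ centered at $p_i$ with log discrepancy $1$ and volume at most $n^n$. Set $\fb_l=\fa_l(w_1)\cap\fa_l(w_2)$. Lemma \ref{lem:standard} applies with $B=\Delta'$, $\kappa=2$ and $\fj=\fm_{p_1}\cap\fm_{p_2}$. The ideal $\In(\fj)$ has colength two, so it misses a non-constant eigenfunction $h$, and $d:=\xi'(h)\le\xi(h)\le2/\theta$.

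Some element of $R'_d$ separates $p_1$ and $p_2$. Otherwise $f-f(p_1)\in\fj$ for all $f\in R'_d$, and $\In(\fj)$ would contain everything of degree $d$. If $X'=W$ and $v'$ is trivial, then $h$ itself separates the two points, because $\In(h-h(p_1))=h$. So both morphisms are injective. An injective morphism of positively graded cones is finite, and in characteristic zero it is birational onto its image.

(2) Choose a homogeneous effective Weil divisor $B$ with $K_{X'}+B\sim0$, and a smooth point $p\notin\Supp(B)$. Let $I_B\subseteq R'$ be the divisorial ideal of $B$. Lemma \ref{lem:standard} applies with $\fb_l=\fm_p^{nl}$, $\kappa=1$ and $\fj=I_B\cap\fm_p$. Since $\fj$ has codimension one in $I_B$, there is a homogeneous $f\in I_B$ with $\In(f)\notin\In(\fj)$. The divisor $H'=\Delta'+\dv(f)-B$ has the required properties.
\end{proof}

\subsection{Log canonical thresholds}

\begin{thm}\label{thm:lct}
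Let $x\in(X,\Delta)$ be a klt singularity of volume density $\theta$, with $X$ $\bQ$-Gorenstein and $x\in\Supp(\Delta)$. Then $\lct_x(X,\Delta;\Delta)\ge\theta/(1-\theta)$.
\end{thm}

\begin{proof}
Let $(W,\Delta_W;\xi)$ be as in Theorem \ref{thm:SDC}. By \eqref{eq:div}, the divisor $\Delta_W$ is nonzero and $\bR$-Cartier. Corollary \ref{cor:degree}(2) with $X'=W$ gives $0<\xi(\Delta_W)\le(1-\theta)/\theta$. By Lemma \ref{lem:volume}(1), the pair $(W,(1+\frac\theta{1-\theta})\Delta_W)$ is lc. The theorem follows by inversion of adjunction on the total space of the degeneration.
\end{proof}

We will also need a bound for the threshold of a subvariety.

\begin{lem}\label{lem:subvariety}
Let $x\in(X,\Delta)$ be a klt singularity of volume density $\theta$. Let $Z\subsetneq X$ be a subvariety which contains $x$ and is smooth at $x$. Then $\lct_x(X,\Delta;I_Z)\ge\theta/3$.
\end{lem}

\begin{proof}
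Take $v_0$ as in Theorem \ref{thm:SDC}, with $\Lambda=3/2$. By Lemma \ref{lem:admissible} for $X'=W$ and inversion of adjunction, $\lct_x(X,\Delta;\dv f)\ge1/(\Lambda v_0(f))$ for all $0\neq f\in\fm_x$. So it suffices to find $f\in I_Z$ with $v_0(f)\le2/\theta$.

The ring $S$ is finite over the subring generated in degrees at most $2/\theta$. Hence there is a constant $c$ such that every homogeneous element of degree $d$ is a sum of products of at least $\theta(d-c)/2$ homogeneous elements of positive degree. We lift these expressions successively to $\cO_{X,x}$. By Izumi's inequality the remainders tend to zero in the $\fm_x$-adic topology. Thus every $f$ lies in $\fm_x^j$ for all $j\le\theta(v_0(f)-c)/2$.

In particular, if $v_0(f)>2/\theta$, then $f^l\in\fm_x^{l+1}$ for $l\gg0$, so the linear part of $f$ vanishes on the reduced tangent cone of $X$. If this held for all $f\in I_Z$, the reduced tangent cone would lie in $T_xZ$. This is impossible, as $\dim T_xZ<n$.
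\end{proof}

\section{Extending cyclic actions to torus actions}\label{sect:action}

The goal of this section is the following statement.

\begin{thm}\label{thm:action}
Let $(X',\Delta')$ be an admissible cone, and assume that the nonzero coefficients of $\Delta'$ are at least $\eta$. Let $r\in\bN^*$, and let $m\colon\epsilon\bZ\to\{0,\dots,r-1\}$ be a function that is additive modulo $r$. Suppose that for some $0<\tau<\min\{\eta,\frac1{20}\}\cdot\theta$ we have
\begin{equation}\label{eq:small}
m(d)\le r\tau d\quad\text{whenever }R'_d\ne0.
\end{equation}
Then there is a $\bG_m$-action on $(X',\Delta')$ which preserves the grading and has weight $m(d)$ on $R'_d$ for all $d\le2/\theta$.
\end{thm}

We keep these assumptions throughout the section. For $c\ge0$, let
\[
\varphi_c\colon X'\to\prod_{0<d\le c}(R'_d)^*
\]
be the evaluation map, and let $X_c$ be the closure of its image. Let $\bG_m$ act on the target so that the coordinates coming from $R'_d$ have weight $m(d)$.

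\begin{prop}\label{prop:invariant}
The variety $X_c$ is $\bG_m$-invariant for every $c\le2/\theta$.
\end{prop}

\begin{proof}
Suppose not, and let $D\le2/\theta$ be the least degree such that $X_D$ is not invariant. Then $D>0$, and $X_{D-\epsilon}$ is invariant.

After increasing $\tau$ slightly, we may assume that $\beta:=1/(2r\tau)$ lies in $\epsilon\bQ$. We grade $R'[t]$ by setting $\deg t=\beta$. Note that
\begin{equation}\label{eq:beta}
\beta r>10/\theta,\qquad\text{and}\qquad\beta m(d)\le d/2\ \text{ whenever }R'_d\ne0.
\end{equation}
The group $\mu_r$ of $r$-th roots of unity acts on $X'\times\bA^1$ with weight $m(d)+i$ on $R'_dt^i$.

\smallskip
\noindent\emph{Step 1: two finite orbits.}
Let $U\subseteq X'$ be the set of smooth points $p\notin\Supp(\Delta')$ such that the orbit $\bG_m\cdot\varphi_D(p)$ is not contained in $X_D$. It is open and dense. Choose a general point $(p,\lambda)\in U\times\bG_m$. Then $\lambda^r\ne1$ and $\lambda\cdot\varphi_D(p)\notin X_D$. Since $\lambda\cdot\varphi_{D-\epsilon}(p)$ is a general point of $X_{D-\epsilon}$, it equals $\varphi_{D-\epsilon}(p')$ for some $p'\in U$. Consequently the identity
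\begin{equation}\label{eq:agree}
f(p')=\lambda^{m(d)}f(p)\qquad(f\in R'_d)
\end{equation}
holds for all $d<D$, and fails for some $f\in R'_D$.

Let $\Sigma\subseteq X'\times\bA^1$ be the union of the $\mu_r$-orbits of $q=(p,1)$ and $q'=(p',\lambda)$. It consists of $2r$ smooth points outside the boundary. Set $\fc_l=\In(I_\Sigma^l)\subseteq S[t]$. The multiplier ideal of $I_\Sigma^{n+1}$ on $(X',\Delta')\times\bA^1$ is $I_\Sigma$. So Lemma \ref{lem:restriction} and \eqref{eq:mult} give
\begin{equation}\label{eq:c}
\cJ\big((W,\Delta_W)\times\bA^1;\fc_l^{(n+1)/l}\big)\subseteq\fc_1,\qquad\lim_{l\to\infty}\frac{\mult(\fc_l)}{l^{n+1}}=2r.
\end{equation}

\smallskip
\noindent\emph{Step 2: the ideal $\fc_l$ contains $t^{j}$ for some $j\le2lD/\beta+O(1)$.}
Let $f_1,\dots,f_k$ be a homogeneous basis of $\bigoplus_{0<d\le D}R'_d$, and put
\[
y_i=f_i-f_i(p)\,t^{m(\deg f_i)}.
\]
These functions vanish on $\mu_r\cdot q$, and they have degree at most $D$ by \eqref{eq:beta}. Let $\fq$ be the ideal that they generate in the subalgebra $C=\bC[y_1,\dots,y_k,t]$ of $R'[t]$.

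Since $p\in U$, there is a polynomial $\Phi$ vanishing on $X_D$ such that $\psi(t)=\Phi(t\cdot\varphi_D(p))$ is a nonzero polynomial. The relation $\Phi(f_1,\dots,f_k)=0$ shows that $\psi(t)\in\fq$. Hence $C/\fq^l$ is spanned by the monomials $y^\alpha t^i$ with $|\alpha|<l$ and $i<i_0$, where $i_0$ is the degree of $\psi$ as a polynomial. For $j=\lceil lD/\beta\rceil+i_0$, all these monomials have smaller degree than $t^j$. So $\fq^l$ contains an element whose part of highest degree is $t^j$.

The same argument applies to $\mu_r\cdot q'$, using the functions $f_i-f_i(p')(t/\lambda)^{m(\deg f_i)}$. The product of the two elements obtained in this way lies in $I_\Sigma^l$, which proves the claim.

\smallskip
\noindent\emph{Step 3: there are an eigenfunction $h$ and an integer $i\ge0$ such that
\[
ht^i\notin\fc_1,\qquad\xi(h)\ge D,\qquad i+1\ge\tfrac45r.
\]}
The linear form
\[
\ell(F)=\frac1r\sum_{\omega\in\mu_r}\omega\cdot\big(F(\omega q')-\lambda^{r-1}F(\omega q)\big)
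\]
on $R'[t]$ vanishes on $I_\Sigma$. For $f\in R'_d$ we have $\ell(ft^i)=0$ unless $r$ divides $m(d)+i+1$. If $m(d)+i+1=r$, then
\[
\ell(ft^i)=\lambda^i\big(f(p')-\lambda^{m(d)}f(p)\big).
\]
In particular, $\ell$ is nonzero on $R'_Dt^{r-1-m(D)}$.

Order the pairs $(d,i)$ first by $d+\beta i$ and then by $i$. Let $(d,i)$ be the least pair such that $\ell$ is nonzero on $R'_dt^i$. By \eqref{eq:beta},
\[
\frac d2+\beta\big(m(d)+i\big)\le d+\beta i\le D+\beta(r-1).
\]
As $\beta r>D$, this forces $m(d)+i+1=r$ and $d\le2D$. By \eqref{eq:agree} we then have $d\ge D$. Moreover $m(d)\le2r\tau D\le r/5$, so $i+1\ge4r/5$.

An element of $R'_dt^i$ on which $\ell$ is nonzero is not congruent modulo $I_\Sigma$ to a sum of smaller terms. So the ideal obtained from $I_\Sigma$ by steps (a) and (b) of Section \ref{sect:admissible} does not contain $R'_dt^i$. Steps (c) and (d) preserve the dimension of this piece. Hence $ht^i\notin\fc_1$ for some eigenfunction $h$ with $\xi'(h)=d$, and $\xi(h)\ge d\ge D$.

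\smallskip
\noindent\emph{Step 4: the contradiction.}
By \eqref{eq:c} and Step 3, for each $l$ there is a $(T\times\bG_m)$-invariant divisorial valuation $u$ over $W\times\bA^1$ such that
\[
A_{(W,\Delta_W)\times\bA^1}(u)+u(ht^i)\le\frac{n+1}l\,u(\fc_l).
\]
It is centered at the vertex, and we scale it so that $u(\fc_l)=l$. Let $u_0$ be its restriction to $W$, which is again divisorial, and let $b=u(t)$. By invariance, $u(\sum f_jt^j)=\min_j\{u_0(f_j)+jb\}$. So $u$ has log discrepancy $A(u_0)+b$ and volume $\vol(u_0)/b$.

Put $s=(i+1)b$. Then $A(u_0)+u_0(h)\le n+1-s$, and Lemma \ref{lem:volume}(2) gives
\[
\vol(u_0)\ge\theta(1+D)\left(1+\frac{1-s}n\right)^{-n}\ge\theta D\,e^{s-1}.
\]
We also have $\vol(u)\le\mult(\fc_l)/l^{n+1}$. Together with \eqref{eq:c} and Step 2, this yields
\[
\theta D\,e^{s-1}\le(2+o(1))\,rb\qquad\text{and}\qquad\beta\le(2+o(1))\,Db
\]
as $l\to\infty$. We multiply these inequalities, and use $rb\le\frac54s$ and $s^2e^{1-s}\le4/e$. The result is
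\[
\theta\beta r\le(4+o(1))(rb)^2e^{1-s}\le\frac{25}e+o(1).
\]
Since $25/e<10$, this contradicts \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}]
By Corollary \ref{cor:degree}(1), $X'$ is the normalization of $X_{2/\theta}$. So the action from Proposition \ref{prop:invariant} lifts to $X'$. It commutes with the grading, and its subgroup $\mu_r$ has weight $m(d)$ on every $R'_d$, since both statements can be checked on the birational model $X_{2/\theta}$. By \eqref{eq:small} and integral dependence, the weights on $R'_d$ lie in $[0,r\tau d]$. Thus for $f\in R'_d$ and $p\in X'$ we can write
\begin{equation}\label{eq:orbit}
f(t\cdot p)=t^{m(d)}g(t^r),\qquad\text{where $g$ is a polynomial of degree at most }\tau d.
\end{equation}

It remains to see that each component $\Gamma$ of $\Delta'$ is invariant. Write the divisor from Corollary \ref{cor:degree}(2) as $H'=\sum c_j\dv(f_j)$, where $c_j>0$, $f_j\in R'_{d_j}$ and $\sum c_jd_j\le1/\theta$. Suppose that $\Gamma$ is not invariant. Then $\bG_m\cdot\Gamma$ is dense in $X'$. So for a general point $p\in\Gamma$, no $f_j$ vanishes identically on the orbit of $p$. The function $f_j(t\cdot p)$ vanishes at $t=1$ to order at least $\ord_\Gamma(f_j)$, so \eqref{eq:orbit} gives $\ord_\Gamma(f_j)\le\tau d_j$. Therefore
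\[
\eta\le\ord_\Gamma(H')\le\tau/\theta<\eta,
\]
a contradiction.
\end{proof}

\section{Existence of $\delta$-plt blowups}\label{sect:blowup}

In this section we prove the main result.

\begin{thm}\label{thm:plt}
Let $x\in(X=\Spec R,\Delta)$ be a klt singularity of volume density $\theta$, whose nonzero coefficients are at least $\eta\in(0,1]$. Let $\delta=\min\{\frac{4\eta}5,\frac1{25}\}\cdot\theta$. Then $x\in(X,\Delta)$ admits a $\delta$-plt blowup whose induced degeneration has volume density $\theta$ at the vertex.
\end{thm}

\subsection{Choice of the weights}

Let $(W=\Spec S,\Delta_W;\xi)$, $v_0$ and $\xi_0$ be given by Theorem \ref{thm:SDC}, with $\xi_0\le\xi\le1.01\,\xi_0$. We enlarge $T$ so that it is maximal among the tori acting effectively on $(W,\Delta_W)$.

Let $\bar x_1,\dots,\bar x_k$ be eigenfunctions that form a basis of the span of all eigenfunctions $h$ with $0<\xi(h)\le2/\theta$. By Corollary \ref{cor:degree}(1), the ring $S$ is finite and birational over $\bC[\bar x_1,\dots,\bar x_k]$. We number them so that $\xi_0(\bar x_1)$ is minimal and $\bar x_1,\dots,\bar x_n$ are algebraically independent. Fix $x_1,\dots,x_k\in R$ with $\ini_{v_0}x_i=\bar x_i$.

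The divisor $\Delta+\dv(dx_1\wedge\dots\wedge dx_n)$ is effective and $\bR$-Cartier. After shrinking $X$ we can therefore write
\begin{equation}\label{eq:boundary}
\Delta+\dv(dx_1\wedge\dots\wedge dx_n)=\sum_{i=k+1}^{k'}c_i\dv(x_i)
\end{equation}
for some $c_i>0$ and $x_{k+1},\dots,x_{k'}\in\fm_x$; the sum may be empty. For these indices put $\bar x_i=\ini_{v_0}x_i$. By \eqref{eq:div}, the identity \eqref{eq:boundary} also holds for $\Delta_W$ and the $\bar x_i$. Its left side is then $T$-invariant, so each $\dv(\bar x_i)$ is invariant and each $\bar x_i$ is an eigenfunction.

Add non-constant eigenfunctions $\bar x_{k'+1},\dots,\bar x_N$ to obtain generators of $S$. Write $S=\bC[z_1,\dots,z_N]/I_W$, and fix finitely many $T$-homogeneous generators $F_j$ of $I_W$. Every element of $\ft$ assigns weights to the $z_i$. Initial forms of power series will always mean the terms of lowest weight.

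For $i\le k$ let $b_i=\lfloor10\,\xi_0(\bar x_i)/\xi_0(\bar x_1)\rfloor\ge10$. Let $\Pi\subseteq\ft$ be the set of $\xi'$ such that $\xi'(\bar x_1)=\frac{10}{11}\xi_0(\bar x_1)$ and
\begin{equation}\label{eq:box}
b_i\,\xi'(\bar x_1)\le10\,\xi'(\bar x_i)\le(b_i+1)\,\xi'(\bar x_1)\qquad(1\le i\le k).
\end{equation}
The weight of any eigenfunction is a non-negative combination of the weights of $\bar x_1,\dots,\bar x_k$. Hence $\frac{100}{121}\xi_0\le\xi'\le\xi_0$ for all $\xi'\in\Pi$. So $\Pi$ is a compact polytope of Reeb vectors, and
\begin{equation}\label{eq:Lambda}
\xi'\le\xi\le\Lambda\xi'\quad\text{for all }\xi'\in\Pi,\qquad\text{where }\Lambda=1.23.
\end{equation}

Any choice of lifts $x_i\in R$ of the $\bar x_i$ for $i>k'$ gives a surjection $\bC[[z]]\to\widehat\cO_{X,x}$. Its kernel $I$ satisfies $\ini_{\xi_0}I=I_W$.

\begin{defn}
A \emph{presentation} is a choice of such lifts, together with elements $G_j\in I$ such that $\ini_{\xi_0}G_j=F_j$. Its \emph{polytope} is the set of $\xi'\in\Pi$ such that, for each $j$, all monomials of $G_j$ have $\xi'$-weight at least $\xi'(F_j)$.
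\end{defn}

Each of these polytopes contains $\frac{10}{11}\xi_0$. Since $\Pi$ is compact, all but finitely many monomials have weight larger than $\xi'(F_j)$ for every $j$ and every $\xi'\in\Pi$. So only finitely many polytopes arise as the presentation varies, and their vertices lie on rational rays.

From now on, $\xi'$ is a vertex of the convex hull of the union of all these polytopes. We fix a presentation whose polytope contains $\xi'$. Put $I'=\ini_{\xi'}I$ and $R'=\bC[z]/I'$, and let $x'_i\in R'$ be the class of $z_i$. Its degree is $d_i=\xi'(\bar x_i)$.

\begin{lem}\label{lem:kc}
The filtration by $\xi'$-weight defines a valuation $w=\epsilon\cdot\ord_E$, where $E$ is a Koll\'ar component over $x\in(X,\Delta)$. The induced degeneration $(X'=\Spec R',\Delta')$ is an admissible cone, of volume density $\theta$ at the vertex.
\end{lem}

\begin{proof}
The polynomials $G'_j=\ini_{\xi'}G_j$ satisfy $\ini_{\xi_0}G'_j=F_j$, so $\ini_{\xi_0}I'\supseteq I_W$. Both ideals have dimension $n$ and $I_W$ is prime, hence they are equal. Thus the filtration of $R'$ by $\xi_0$-weight has graded ring $S$. It follows that $R'$ is a normal domain, and that this filtration comes from a homogeneous valuation $v'$ with $\ini_{v'}x'_i=\bar x_i$. In turn, the filtration of $\cO_{X,x}$ by $\xi'$-weight comes from a valuation $w$ with $\gr_wR=R'$ and $\ini_wx_i=x'_i$. It is divisorial, because its value group is cyclic and $\dim R'=n$.

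By \eqref{eq:div}, the identity \eqref{eq:boundary} holds for $\Delta'=\ini_w(\Delta)$ and the $x'_i$. So $K_{X'}+\Delta'$ is $\bR$-Cartier, and a second application of \eqref{eq:div} gives $\ini_{v'}(\Delta')=\Delta_W$. Hence $(X',\Delta')$ is admissible. By Lemma \ref{lem:admissible} it is klt, so $E$ is a Koll\'ar component. The density at the vertex is at least $\theta$ by the same lemma, and at most $\theta$ by lower semicontinuity.
\end{proof}

The next lemma is where we use that $\xi'$ is a vertex.

\begin{lem}\label{lem:extreme}
Let $\zeta$ be a $\bG_m$-action on $(X',\Delta')$ that preserves the grading, such that $x'_i$ is homogeneous of weight $m_i$ for each $i\le k$. Assume that $10m_i=bm_1$ whenever $i\le k$, $b\in\bN$ and $10d_i=bd_1$. Then $(m_1,\dots,m_k)$ is a multiple of $(d_1,\dots,d_k)$.
\end{lem}

\begin{proof}
We first move $\zeta$ to $W$. The restriction of $v'$ to $\bC(x'_1,\dots,x'_n)$ is a monomial valuation, so it is $\zeta$-invariant. It has finitely many extensions to $\bC(X')$, and $\bC^*$ acts trivially on every finite set. Hence $v'$ is $\zeta$-invariant, and $\zeta$ induces an action on $(W,\Delta_W)$. This action commutes with $T$, because both are diagonal on the generators $\bar x_1,\dots,\bar x_k$ of $\bC(W)$. By maximality of $T$, it is given by a cocharacter $\zeta\in\ft$.

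Next we change the presentation so that all $x'_i$ are $\zeta$-homogeneous. This already holds for $i\le k$. It also holds for $k<i\le k'$, since $\dv(x'_i)$ is $\zeta$-invariant by \eqref{eq:boundary}. For $i>k'$, the difference between $x'_i$ and its component of $\zeta$-weight $\zeta(\bar x_i)$ has degree $d_i$ and $v'$-value greater than $\xi_0(\bar x_i)$. So it is represented by a polynomial $P_i(z)$ whose monomials have $\xi'$-weight $d_i$ and $\xi_0$-weight greater than $\xi_0(\bar x_i)$. Replace $x_i$ by $x_i-P_i(x_1,\dots,x_N)$, and rewrite the $G_j$ in the new coordinates. This coordinate change preserves the $\xi'$-grading and all initial forms for $\xi_0$. So we again have a presentation whose polytope contains $\xi'$, and now $I'$ is $\zeta$-homogeneous.

Finally we adjust the equations. Let $G''_j\in I'$ be the component of $G'_j=\ini_{\xi'}G_j$ of $\zeta$-weight $\zeta(F_j)$. Then $G'_j-G''_j\in I'$ has $\xi_0$-order greater than $\xi_0(F_j)$. The polynomials $F_l=\ini_{\xi_0}G'_l$ generate $\ini_{\xi_0}I'$. So division, carried out in the finite dimensional space of polynomials of $\xi'$-weight $\xi'(F_j)$, gives
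\[
G'_j-G''_j=\sum_lQ_{jl}G'_l,
\]
where each nonzero summand is $\xi'$-homogeneous of that weight and has $\xi_0$-order greater than $\xi_0(F_j)$. Replace $G_j$ by $G_j-\sum_lQ_{jl}G_l$. The result is a presentation whose polytope contains $\xi'$, and in which $\ini_{\xi'}G_j=G''_j$ is $\zeta$-homogeneous.

Consider the homogeneous linear inequalities that define this polytope. Each one that is an equality at $\xi'$ is also an equality at $\zeta$. For those coming from the $G_j$ we have just arranged this, and for \eqref{eq:box} it is the hypothesis. So for $0<s\ll1$, both rays spanned by $\xi'\pm s\zeta$ meet the polytope. As $\xi'$ is a vertex of the convex hull of all the polytopes, $\zeta$ must be a multiple of $\xi'$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:plt}]
Let $\pi\colon Y\to X$ be the plt blowup from Lemma \ref{lem:kc}. Shrink $X$ so that the volume density is greater than $\theta/2$ everywhere. Suppose that some exceptional divisor $G$ over $Y$ has
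\[
a:=A_{Y,\Delta_Y+E}(G)\le\delta,
\]
and let $Z\subseteq Y$ be its center. If $Z\not\subseteq E$, then Lemma \ref{lem:subvariety} at a general point of $\pi(Z)$ gives $a\ge\theta/6>\delta$. So $Z\subsetneq E$.

Choose $r\in\bN^*$ with $r\cdot\ord_G(E)\in\bZ$. For $d\in\epsilon\bZ$, let $m(d)\in\{0,\dots,r-1\}$ be the residue of $-r\cdot\ord_G(E)\cdot d/\epsilon$ modulo $r$. Put $\tau=\Lambda a$. Since $\Lambda<5/4$, we have
\[
0<\tau<\min\left\{\eta,\tfrac1{20}\right\}\cdot\theta.
\]
Let $f\in R$ satisfy $w(f)=d>0$. By \eqref{eq:Lambda}, Lemma \ref{lem:admissible} and \eqref{eq:adjunction},
\[
0\le\ord_G(D_f)\le\tau d.
\]
On the other hand, $r\cdot\ord_G(D_f)$ is an integer congruent to $m(d)$ modulo $r$, because $\ord_G(f)\in\bZ$. This proves \eqref{eq:small}. For $i\le k$ we have $d_i\le2/\theta$ and so $\tau d_i<1/10$. Hence
\begin{equation}\label{eq:orders}
r\cdot\ord_G(D_{x_i})=m(d_i)\qquad(1\le i\le k).
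\end{equation}

Theorem \ref{thm:action} now gives a $\bG_m$-action on $(X',\Delta')$ for which $x'_i$ has weight $m(d_i)$, for all $i\le k$. Suppose that $10d_i=bd_1$ with $i\le k$ and $b\in\bN$. Then $10m(d_i)$ and $bm(d_1)$ are congruent modulo $r$, and both lie between $0$ and $10r\tau d_i<r$. So they are equal. By Lemma \ref{lem:extreme} and \eqref{eq:orders}, there is a constant $c$ with
\[
\ord_G(D_{x_i})=c\,d_i\qquad(1\le i\le k).
\]
The ring $R'/(x'_1,\dots,x'_k)$ is finite dimensional, since $S/(\bar x_1,\dots,\bar x_k)$ is. So the divisors $D_{x_1},\dots,D_{x_k}$ have no common point on $E$, which forces $c=0$. Thus none of them contains $Z$.

Let $E^\circ\subseteq E$ be the complement of these divisors. As $\bar x_1,\dots,\bar x_k$ generate $\bC(W)$, the degrees $d_1,\dots,d_k$ generate $\epsilon\bZ$. So some Laurent monomial in $x'_1,\dots,x'_k$ has degree $\epsilon$. It identifies the open subset $\{x'_1\cdots x'_k\ne0\}$ of $(X',\Delta')$ with $(E^\circ,\Delta_E|_{E^\circ})\times\bG_m$.

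By Lemma \ref{lem:admissible}, the density of $(X',\Delta')$ is at least $\theta$ everywhere. We apply Lemma \ref{lem:subvariety} to $(Z\cap E^\circ)\times\bG_m$ at a general point. It shows that the ideal of $Z$ has log canonical threshold at least $\theta/3$ on $(E,\Delta_E)$, at the generic point of $Z$. By inversion of adjunction, the same holds on $(Y,\Delta_Y+E)$. Since $\ord_G(I_Z)\ge1$, we obtain $a\ge\theta/3>\delta$. This contradiction shows that $\pi$ is a $\delta$-plt blowup. The assertion about the degeneration is part of Lemma \ref{lem:kc}.
\end{proof}

\section{Examples and discussions}

We finish by testing the bounds. Suppose that $E$ is a Koll\'ar component and that some component of $\Delta_E$ has coefficient $1-a$. On a log resolution, the blowup of the corresponding divisor in the strict transform of $E$ has log discrepancy $a$ for $(Y,\Delta_Y+E)$. So the plt blowup of $E$ is not $a$-plt.

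\begin{expl}\label{ex:hyperplane}
Let $0<\theta<1$ and $(X,\Delta)=(\bA^n,(1-\theta)\dv(z_1))$. The monomial valuation with weights $(\theta^{-1},1,\dots,1)$ computes the local volume of this toric pair at the origin, and the volume density is $\theta$. We have $\lct_0(X,\Delta;\Delta)=\theta/(1-\theta)$, so Theorem \ref{main:lct} is sharp.

For any Koll\'ar component $E$, the strict transform of $\Delta$ meets $E$ and contributes a component of $\Delta_E$ with coefficient at least $1-\theta$. So there is no $\theta$-plt blowup.
\end{expl}

The next example extends \cite[Example 7.1]{Zhu-I} to all dimensions.

\begin{expl}\label{ex:Brieskorn}
Let $n\le a_1<\dots<a_n$ be pairwise coprime integers, and consider
\[
X=\bA^n,\qquad\Delta=\eta\cdot\dv(z_1^{a_1}+\dots+z_n^{a_n}),\qquad\eta=\frac1{a_1}+\dots+\frac1{a_{n-1}}.
\]
The blowup with weights proportional to $(1/a_1,\dots,1/a_n)$ has exceptional divisor $E\cong\bP^{n-1}$, and
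\[
\Delta_E=\eta H_0+\sum_{i=1}^n\left(1-\frac1{a_i}\right)H_i
\]
for hyperplanes $H_0,\dots,H_n$ in general position. The degree of $-(K_E+\Delta_E)$ is $1/a_n$. So the singularity is klt and $E$ is a Koll\'ar component.

All coefficients of $\Delta_E$ are at most $1-1/a_n$, so $A_{E,\Delta_E}\ge A_E/a_n$. An effective divisor of degree one on $\bP^{n-1}$ is lc. It follows that the $\alpha$-invariant of $(E,\Delta_E)$ is at least $1$. By \cite[Theorem 4.3]{Pro00}, $E$ is the only Koll\'ar component. It therefore computes the local volume \cite[Theorem 1.3]{LX20}, and
\[
\hvol(0,X,\Delta)=\frac{a_1\cdots a_n}{a_n^n}.
\]
The coefficient of $H_n$ shows that there is no $\frac1{a_n}$-plt blowup.

If $n=2$, then $1/a_2=4\eta\theta$. For general $n$, if $a_n\le2a_2$, then
\[
\frac1{a_n}\le2^{n-2}\eta\cdot\hvol(0,X,\Delta).
\]
Here $\eta$ is comparable to $1/a_1$ and the local volume is comparable to $a_1/a_n$, so the two can be made small independently. Hence in each dimension the largest possible $\delta$ in Conjecture \ref{conj:HLQ} has order exactly $\eta\varepsilon$.
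\end{expl}

Let $c$ be the supremum of the constants such that every klt singularity, in every dimension, has a $c\eta\theta$-plt blowup. Theorem \ref{main:plt} and Example \ref{ex:hyperplane} show that $\frac1{25}\le c\le1$. Our argument does not determine $c$.

\begin{que}
Is $c=1$?
\end{que}

\end{document}
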